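\documentclass[12pt]{amsart}
\usepackage{amssymb,mathrsfs,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{utheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Coh}{Coh}\DeclareMathOperator{\Eis}{Eis}
\DeclareMathOperator{\Bez}{Bez}\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\ind}{ind}\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\fib}{fib}
\newcommand{\C}{\mathbf C}\newcommand{\Qp}{\mathbb Q_p}\newcommand{\one}{\mathbf 1}
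\newcommand{\bbG}{\mathbb G}\newcommand{\bbB}{\mathbb B}\newcommand{\bbT}{\mathbb T}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cF}{\mathcal F}
\newcommand{\vF}{\check{\mathcal F}}
\newcommand{\sH}{\mathscr H}\newcommand{\sK}{\mathscr K}\newcommand{\sD}{\mathscr D}
\newcommand{\sT}{\mathscr T}\newcommand{\sS}{\mathscr S}\newcommand{\sE}{\mathscr E}
\newcommand{\sP}{\mathscr P}\newcommand{\sC}{\mathscr C}
\newcommand{\frg}{\mathfrak g}\newcommand{\frb}{\mathfrak b}\newcommand{\frt}{\mathfrak t}
\newcommand{\frh}{\mathfrak h}\newcommand{\frv}{\mathfrak v}\newcommand{\fm}{\mathfrak m}
\newcommand{\hG}{\hat G}\newcommand{\hB}{\hat B}\newcommand{\hT}{\hat T}
\newcommand{\hg}{\hat{\mathfrak g}}\newcommand{\hb}{\hat{\mathfrak b}}
\newcommand{\htt}{\hat{\mathfrak t}}
\newcommand{\St}{\mathrm{St}}\newcommand{\Fl}{\mathrm{Fl}}\newcommand{\sfB}{\mathsf B}

\begin{document}

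\title[From category $\cO^\infty$ to coherent sheaves]{From category $\cO^\infty$ to coherent sheaves on stacks of $p$-adic Langlands parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split reductive $p$-adic group. We consider the triangulated category generated by the Orlik--Strauch representations of $G$ with a given regular algebraic infinitesimal character and Iwahori-spherical smooth part. We prove that, over $\mathbb C_p$, it embeds fully faithfully into the derived category of coherent sheaves on an explicit stack attached to the dual group. For $\mathrm{GL}_n(\Qp)$ this stack is a local model of the stack of $(\varphi,\Gamma)$-modules at its semistable points. There is no genericity hypothesis, so the representations carrying $\mathscr L$-invariants are included. The main new tool is an action of the Hyodo--Kato Frobenius on the part of the distribution algebra which is seen by category $\cO^\infty$.
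\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Fix a finite extension $F/\Qp$ with residue field of order $q$, a connected split reductive group $\bbG$ over $F$, a Borel subgroup $\bbB$ and a split maximal torus $\bbT\subseteq\bbB$. Orlik and Strauch \cite{OS} attached an admissible locally $F$-analytic representation $\cF^G_P(M,\pi)$ of $G=\bbG(F)$ to a module $M$ in a parabolic category $\cO$ and a smooth representation $\pi$ of the Levi quotient of $P$. With a view to derived categories, Agrawal and Strauch \cite{AS} used logarithms on $T$ to extend this to the extension closure $\cO^\infty$. The dual of their representation is
\[ \vF^G_P(M,\pi)=D(G)\otimes_{D(\frg,P)}\big(\mathrm{Lift}(M,\log)\otimes\pi'\big). \]
They also showed that Breuil's representation $\Sigma(k,\mathscr L)$ is not of this form, although it is an iterated extension of such representations. Arithmetic information thus lies in extensions which the functor does not produce. Our aim is to describe all extensions, in all degrees, when $\pi$ is Iwahori-spherical.

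Let $E$ be the coefficient field and $\lambda$ a dominant algebraic weight. Let $\cO_\lambda\subseteq\cO^\infty_\lambda$ be the blocks containing the finite dimensional module $L(\lambda)$. Put $\Lambda=T/T_0$, where $T_0$ is the maximal compact subgroup. For an $E[\Lambda]$-module $V$ of finite length, let $\pi_V=V^*\otimes\delta_B^{1/2}$. We define the \emph{principal block} $\sP_\lambda$ to be the thick subcategory of the derived category of all $D(G)$-modules which is generated by the $\vF^G_B(M,\pi_V)$ with $M\in\cO_\lambda$.

Let $\hG\supseteq\hB\supseteq\hT$ be the dual groups over $\C=\mathbb C_p$. For a subgroup $H\subseteq\hG$, put
\[ Y_H=(H\times\frh)/H,\qquad \nu:Y_H\to\frh/H,\quad \nu(\varphi,N)=N-q\Ad(\varphi)N, \]
and set
\[ X=Y_{\hG}\times_{\hg/\hG}\hb/\hB,\qquad \St=\hb/\hB\times_{\hg/\hG}\hb/\hB. \]
Thus $X$ classifies a pair $(\varphi,N)$ together with a flag preserved by $\nu(\varphi,N)$. The locus $\nu=0$ is the stack of filtered $(\varphi,N)$-modules. The stack $Y_{\hB}\times_{\hg/\hG}\hb/\hB$ has a proper map $\mu$ to $X$, a map $\nu$ of finite Tor dimension to $\St$, and a map to $\hT=\operatorname{Spec}\C[\Lambda]$. For coherent complexes $K$ on $\St$ and $V$ on $\hT$ we put
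\[ \Eis(K,V)=\mu_*\big(\nu^*(K\otimes\cO(\rho,-\rho))\otimes V\big)\in D^b\Coh(X). \]
Finally, let $\Bez$ be Bezrukavnikov's functor from $\cO^\infty_\lambda$ to $D^b\Coh(\St)$, normalized as in \ref{hecke-facts} and Proposition \ref{bez}.

\begin{utheorem}
There is an exact functor $\mathfrak A:\sP_\lambda\to D^b\Coh(X)$ with
\[ \mathfrak A\big(\vF^G_B(M,\pi_V)\big)\cong\Eis(\Bez(M),V)\qquad (M\in\cO_\lambda), \]
and the following hold.
\begin{enumerate}[(i)]
\item (Theorem \ref{main}) For all $\mathcal M,\mathcal N\in\sP_\lambda$ and all $i$, the functor induces an isomorphism
\[ \Ext^i_{D(G)}(\mathcal M,\mathcal N)\otimes_E\C\cong\Ext^i_X(\mathfrak A\mathcal M,\mathfrak A\mathcal N). \]
\item (Proposition \ref{contains}) The category $\sP_\lambda$ contains $\vF^G_P(M,\pi)$ for every standard parabolic $P$, every $M\in\cO^{\mathfrak p,\infty}_\lambda$, and every $\pi$ of finite length with Iwahori-spherical constituents.
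\item (Corollary \ref{local-model}) For $G=\mathrm{GL}_n(\Qp)$, the Artinian points of $X$ along the supports of these sheaves classify the $(\varphi,\Gamma)$-modules over the Robba ring, of given distinct integral weights, which become successive extensions of unramified characters when $t$ is inverted.
\end{enumerate}
\end{utheorem}

In particular, $\sP_\lambda\otimes_E\C$ depends only on $q$ and the root datum, up to direct summands. Also, the smooth Bernstein centre acts on it (Corollary \ref{consequences}).

Emerton, Gee and Hellmann conjecture the existence of a functor from locally analytic representations to coherent sheaves on the stack of $(\varphi,\Gamma)$-modules, and they expect Bezrukavnikov's functor to describe it on Orlik--Strauch representations \cite[6.2.4, 6.2.27]{EGH}. That functor is not expected to be full on all representations (see the introduction of \cite{LSW}). Our theorem constructs a functor of the predicted kind on the principal block, with values in sheaves on a local model, and shows that there it is fully faithful. The embedding theorems in the literature closest to ours concern smooth representations in characteristic zero \cite{BCHN}, which we use as an input, and torsion representations of $\mathrm{GL}_2(\Qp)$ \cite{DEG}. Hellmann, Hernandez and Schraen \cite{HHS} identified a patching functor for $\mathrm{GL}_3$ with Bezrukavnikov's functor at generic crystalline points, using the local model of \cite{BHS}. Many individual Ext groups in $\sP_\lambda$ have been computed, notably by Schraen \cite{Sc}, Breuil--Qian \cite{BQ} and Qian \cite{Q}. We do not treat ramified smooth parts or non-integral weights. The identification in (iii) involves choices, and we prove no local-global compatibility.

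Here is the idea of the proof. Both categories are categories of modules over a monad on the product of category $\cO^\infty$ and the unramified representations of $T$. On each side, a geometric lemma filters the monad by twisting functors, one for each $w\in W$. On each side, the monad acts on $L(\lambda)$ through the Iwahori--Hecke algebra. These two facts say nothing yet about the higher products. We show that they do determine the monad if it is equivariant for the grading automorphism of category $\cO^\infty$. On the dual side, this symmetry rescales $N$. On the automorphic side it is not visible in terms of representations. We find it by regarding $D(G)$ as an algebraic $D$-module on $\bbG$ and letting the Hyodo--Kato Frobenius act on analytic de Rham complexes.

Using Frobenius weights to remove higher products is an idea of Deligne; see \cite{PZ} for a recent rigid analytic instance. Our monads resemble the gluing data of Kazhdan and Laumon \cite{KL}. The estimates in Section \ref{steinberg} are of the ``window'' type familiar from \cite{HL}.

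\subsection*{Structure of the paper}

Part I contains the proof of the embedding theorem. Part II supplies three geometric results, none of which uses Part I: the Frobenius on $D$-modules, weight estimates on $\St$, and the local model.

\subsection*{Notation}

The field $E\subseteq\C$ is finite over $F$ and contains $\sqrt q$. The letter $\Bbbk$ stands for $E$ or $\C$. As in \cite{AS}, $G,B,T$ are groups of $F$-points, $D(-)$ and $D^\infty(-)$ denote locally analytic and smooth distributions with compact support, and $D(\frg,B)$ is the subring of $D(G)$ generated by $U(\frg)$ and $D(B)$. We fix a compact open subgroup $G_0$ with $G=G_0B$, and put $B_0=G_0\cap B$. The line bundle $\cO(\rho)$ on $\Fl=\hG/\hB$ is ample, so its fibre at $\hB$ has weight $-\rho$. The bundles $\cO(\pm\rho,\pm\rho)$ on $\Fl\times\Fl$ are $\hG$-equivariant even when $\cO(\rho)$ is not.

Derived categories are regarded as stable $\infty$-categories. Functors and fibre products are derived, and $\Hom$ in such a category is the complex of morphisms. If $\Psi$ is an autoequivalence of $\sC$, then $\sC^\Psi$ is the category of objects $A$ equipped with an isomorphism $\Psi A\cong A$. Its $\Hom$ complexes are the fibres of $\Psi-1$.

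\part*{Part I}

\section{Preliminaries}

\subsection{Soergel bimodules}

Let $R=\cO(\htt)=\operatorname{Sym}(\frt_\C)$, with $\frt_\C$ in degree one, and let $\fm$ be its augmentation ideal. The twist $(1)$ lowers degrees by one, so it multiplies graded ranks in $\mathbb Z[v^{\pm1}]$ by $v^{-1}$. For a simple reflection $s$ let $\sfB_s=R\otimes_{R^s}R$. Let $(\sK,*)$ be the idempotent completion of the bounded homotopy category of ungraded Soergel bimodules. It is rigid, since $\sfB_s$ is self-dual. Define graded complexes
\[ J_s=\fib(R\to\sfB_s(1)),\qquad \Delta_s=\fib(\sfB_s\to R). \]
We use the following facts \cite{Ro,LW}. One has $J_s^{-1}=\Delta_s[1]$ and $\sfB_s*\Delta_s=\sfB_s(-1)$. The product $J_w$ of the $J_s$ along a reduced word depends only on $w$. Finally, $\Hom(R,J_w)=0$ for $w\ne1$.

Let $\epsilon$ be the monoidal functor to complexes of vector spaces which kills $\fm$ and all $\sfB_s$. It is unique up to unique monoidal isomorphism, and $\epsilon(J_w)=\C$.

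\begin{lemma}\label{ranks}
If $K$ is a product of bimodules $\sfB_s$, then $\Hom(K,J_w)[\ell(w)]$ is a free graded $R$-module in cohomological degree zero. Its graded rank $r_w(K)$ satisfies $r_w(R)=\delta_{w,1}$ and, for $ws>w$,
\[ r_w(K*\sfB_s)=r_w(K)+r_{ws}(K),\qquad r_{ws}(K*\sfB_s)=v^{-1}\big(r_w(K)+r_{ws}(K)\big). \]
\end{lemma}

\begin{proof}
Induct on the number of factors. The first formula comes from the triangle $\sfB_s\to R\to J_s^{-1}$ and the identity $\Hom(K*J_s^{-1},J_w)=\Hom(K,J_{ws})$. The second follows from $\sfB_s*J_s^{-1}=\sfB_s(-1)[1]$.
\end{proof}

The next lemma is a form of the contractibility of subword complexes \cite{KM}.

\begin{lemma}\label{degree-zero}
Let $b$ be a word in the simple reflections and $J_b$ the corresponding product. Let $H(b,w)$ be the part of $\Hom(J_b,J_w)$ of internal degree zero. If $b$ contains a reduced word for $w$ as a subword, then $\epsilon:H(b,w)\to\C$ is a quasi-isomorphism. Otherwise $H(b,w)=0$.
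\end{lemma}

\begin{proof}
The case of the empty word was recalled above. Let $b=b's$. If $ws<w$, cancelling $J_s$ gives $H(b,w)=H(b',ws)$. Suppose $ws>w$. If $K$ is a product of bimodules $\sfB_t(1)$, Lemma \ref{ranks} shows that every $r_x(K)$ lies in $\mathbb Z[v]$, and hence that $r_w(K*\sfB_s(1))\in v\mathbb Z[v]$. The terms of $J_{b'}$ are sums of such $K$. So the triangle $J_b\to J_{b'}\to J_{b'}*\sfB_s(1)$ gives $H(b,w)=H(b',w)$. Both identifications commute with $\epsilon$. The subword condition obeys the same recursion, by the lifting property of the Bruhat order.
\end{proof}

\subsection{The Hecke category}

For a smooth $F$-variety $Y$, let $\sD(Y)$ be the derived category of algebraic $D$-modules on $Y_\Bbbk$. We normalize the operations so that $\one_Y=\cO_Y$ plays the role of the constant sheaf in degree zero. The category $\sD(\bbG)$ is monoidal for $K*L=m_*(K\boxtimes L)$. The global sections of the right module attached to $K$ form a $U(\frg)$-bimodule, and $*$ corresponds to $\otimes_{U(\frg)}$. In this way $\sD(\bbG)$ acts on complexes of $\frg$-modules.

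Let $\sH^c\subseteq\sD(\bbG)$ be the stable subcategory generated by the objects $j_!\one_U$, where $U$ is an open union of Bruhat cells. Let $\sH=\Ind(\sH^c)\subseteq\sD(\bbG)$. Write $\one=\one_\bbG$, and $K_g$ for the $*$-stalk of $K$ at $g$.

\begin{para}\label{hecke-facts}
We recall three standard facts.
\begin{enumerate}[(H1)]
\item The category $\sH$ is closed under $*$. It has a unit $e$, which represents $K\mapsto K_1^\vee$. The object $e$ is an idempotent coalgebra in $\sD(\bbG)$ and is central among the modules supported on $\bbB$. The right adjoint of $\sH\subseteq\sD(\bbG)$ is $K\mapsto e*K*e$.
\item (Localization \cite{BG,BN}.) There is a $\sD(\bbG)$-linear equivalence between $\sD(\bbG)*e$ and the category of complexes of $\frg$-modules with the generalized infinitesimal character of $L(\lambda)$. It identifies $\sH^c$ with the bounded complexes with cohomology in $\cO^\infty_\lambda$, and $\one$ with a shift of $L(\lambda)$.
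\item (\cite{BY,BR}.) Let $\Bbbk=\C$. The cofree-monodromic tilting objects of $\sH$ form a monoidal subcategory with $\Hom$ complexes in degree zero, equivalent to the category of Soergel bimodules over the completion $\hat R$. The resulting monoidal functor $\sK\to\sH$ identifies the objects of $\sK$ on which $\fm$ acts nilpotently with $\sH^c$. The image of $J_w$ represents $K\mapsto K_{\dot w}^\vee$, and $\epsilon$ corresponds to $\Hom(\one,-)=R\Gamma_{\rm dR}(\bbG,-)$.
\end{enumerate}
The references for (H3) state the Verdier dual assertion for constructible sheaves. One passes to $D$-modules by the Riemann--Hilbert correspondence and a field isomorphism $\C\cong\mathbb C$. Central isogenies are harmless in characteristic zero. It follows from (H3) that the objects of $\sH^c$ are dualizable in $\sH$. This can be tested after extending scalars, so it also holds over $E$. Note also that $K*\one=\epsilon(K)\otimes\one=\one*K$ and $\End(\one)=R\Gamma_{\rm dR}(\bbG)$.
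\end{para}

Fix $a\in\C^\times$ which is not a root of unity; its value is specified in Proposition \ref{aut-bruhat}. Let $\Psi$ be the monoidal autoequivalence of $\sK$ and $\sH$ given by the automorphism of $R$ which is $a^n$ in degree $n$. Graded complexes, such as $J_w$, are naturally $\Psi$-equivariant.

\begin{lemma}\label{recognition}
Let $\Phi$ be a $\C$-linear monoidal autoequivalence of $\sH$. Suppose that $\Phi J_s\cong J_s$ for all $s$, and that $\Phi$ and $\Psi$ agree on $\End(e)=\hat R$. Then $\Phi\cong\Psi$ as monoidal functors.
\end{lemma}

\begin{proof}
The object $\sfB_s$ is the cone of any generator of the cyclic module $H^0\Hom(J_s,e)$. So $\Theta=\Phi\Psi^{-1}$ fixes the isomorphism class of each Soergel bimodule. It is linear for both actions of $\hat R$. By (H3) it is enough to trivialize $\Theta$ on this ordinary monoidal category.

The forgetful functor $\mathbb V$ to bimodules is corepresented by the Soergel bimodule $P=\hat R\otimes_{\hat R^W}\hat R$. Hence $\Theta P\cong P$ gives $\mathbb V\Theta\cong\mathbb V$. The two resulting monoidal structures on $\mathbb V$ differ by a natural automorphism of $(K,L)\mapsto K\otimes_{\hat R}L$. Taking $K=L=P$, we see that it is multiplication by a unit of $\hat R\otimes_{\hat R^W}\hat R\otimes_{\hat R^W}\hat R$. By associativity, this unit is an Amitsur $2$-cocycle. The tensor powers of $\hat R$ over $\hat R^W$ are complete local rings with residue field $\C$. So the logarithm and the exactness of the additive Amitsur complex show that the cocycle is a coboundary. Therefore $\mathbb V\Theta\cong\mathbb V$ monoidally. As $\mathbb V$ is fully faithful, the lemma follows.
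\end{proof}

\section{A rigidity theorem}

In this section $\Bbbk=\C$. Let $\sT^c$ be the bounded derived category of $\C[\Lambda]$-modules of finite length, and let $\sT=\Ind(\sT^c)$. Let $\sS$ be the monoidal category of continuous endofunctors of $\sT$. It contains the functors $w_*$ for $w\in W$. The category $\sE=\sH\otimes\sS$ is the category of right $\sK$-linear continuous endofunctors of $\sH\otimes\sT$. An object $A\in\sE$ is the same thing as the exact functor
\[ (K,V,V')\mapsto\Hom\big(K\boxtimes V,A(e\boxtimes V')\big),\qquad K\in\sH^c,\quad V,V'\in\sT^c. \]
We let $\Psi$ act trivially on $\sT$ and $\sS$. Then $\epsilon$ gives a monoidal functor $\sE^\Psi\to\sS^\Psi$.

\begin{definition}
An algebra $A$ in $\sE^\Psi$ is of \emph{Bruhat type} if its underlying object has a finite filtration in $\sE^\Psi$ with graded pieces $J_w\boxtimes w_*$, where each $w\in W$ occurs once.
\end{definition}

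In that case $\epsilon A$ is $t$-exact, so it amounts to an exact monad on the abelian category of modules of finite length.

\begin{theorem}\label{rigidity}
Let $A$ and $A'$ be algebras of Bruhat type. Every isomorphism of monads $\epsilon A\cong\epsilon A'$ lifts to an isomorphism of algebras $A\cong A'$.
\end{theorem}

\begin{proof}
The objects $J_b\boxtimes x_*$ are the torsion parts of compact objects of the category $\Ind(\sK)\otimes\mathrm{QCoh}(\hT\times\hT)$. Morphisms between torsion parts are computed by completion. Therefore
\[ \Hom_\sE(J_b\boxtimes x_*,J_w\boxtimes w_*)=\prod_n\Hom(J_b,J_w)_n\otimes\Hom_\sS(x_*,w_*). \]
Here $\Hom_\sS(x_*,w_*)$ is the product of the completions, at closed points, of the $\Hom$ complex between the structure sheaves of the graphs of $x$ and $w$. It lies in degrees $\ge1$ when $x\ne w$. Since $a$ is not a root of unity, $\Psi-1$ is invertible on the factors with $n\neq0$. Hence
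\[ \Hom_{\sE^\Psi}(J_b\boxtimes x_*,J_w\boxtimes w_*)=H(b,w)\otimes\Hom_{\sS^\Psi}(x_*,w_*). \]
Now let $x$ be the product of the word $b$, and consider the map $\epsilon$ from this complex to $\Hom_{\sS^\Psi}(x_*,w_*)$. By Lemma \ref{degree-zero}, either it is an isomorphism, or its source vanishes and $x\ne w$. In both cases its cone lies in degrees $\ge1$.

This property is preserved by extensions in each variable. So for $A_0,\dots,A_n\in\{A,A'\}$ and $n\geq 0$, the map of spaces
\[ \operatorname{Map}_{\sE^\Psi}(A_1*\dots*A_n,A_0)\to\operatorname{Map}_{\sS^\Psi}(\epsilon A_1\circ\dots\circ\epsilon A_n,\epsilon A_0) \]
is an equivalence. Thus $\epsilon$ is fully faithful on the planar $\infty$-operad spanned by $A$ and $A'$, and hence on its algebras.

It remains to see that the given isomorphism lies in $\sS^\Psi$. The equivariant structure on $\epsilon A$ is an automorphism which preserves the filtration and is the identity on the graded pieces. It is the identity, because $H^0\Hom_\sS(x_*,w_*)=0$ for $x\ne w$. The same applies to $A'$.
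\end{proof}

\begin{para}\label{monads}
Our algebras arise as follows. Let $\sC$ be an idempotent complete stable category with a right action of $\sK$. Let $I:\sK\times\sT^c\to\sC$ be $\sK$-linear and exact in each variable. Let $\sC_I$ be the thick subcategory generated by the $I(K,V)$ with $K\in\sH^c$.

The induced functor $\sH\otimes\sT\to\Ind(\sC_I)$ has a continuous and conservative right adjoint, which is $\sK$-linear because $\sK$ is rigid. By the Barr--Beck--Lurie theorem \cite[4.7.3.5]{Lu},
\[ \Ind(\sC_I)=\Mod_{A_I}(\sH\otimes\sT) \]
for an algebra $A_I\in\sE$. It lifts to $\sE^\Psi$ if the data are $\Psi$-equivariant. For $K\in\sH^c$ we have
\begin{equation}\label{monad-formula}
\Hom\big(K\boxtimes V,A_I(e\boxtimes V')\big)=\Hom_\sC\big(I(K,V),I(R,V')\big).
\end{equation}
Indeed, $e$ is the colimit of the duals $e_n$ of the Koszul complexes on $n$-th powers of generators of $\fm$, and the pro-object $(K*e_n^\vee)_n$ is isomorphic to $K$.

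The functor $V\mapsto\one\boxtimes V$ intertwines the monads $\epsilon A_I$ and $A_I$. If $A_I$ is of Bruhat type, it follows that for modules $V,V'$ of finite length
\begin{equation}\label{kleisli}
H^0\Hom\big(I(\one,V),I(\one,V')\big)=H^0\Hom\big(V,(\epsilon A_I)V'\big),
\end{equation}
compatibly with composition. So the objects $I(\one,V)$ form the Kleisli category of $\epsilon A_I$, and they determine this monad.
\end{para}

\begin{para}\label{iwahori}
Let $\mathsf H\supseteq\C[\Lambda]$ be the Iwahori--Hecke algebra of $G$ with its Bernstein subalgebra. We call $V\mapsto\mathsf H\otimes_{\C[\Lambda]}V$ the \emph{Hecke monad}. The algebra $\mathsf H$ has an anti-automorphism fixing $\Lambda$ and an automorphism inverting $\Lambda$. So the usual choices of conventions do not affect the isomorphism class of this monad.
\end{para}

\section{The automorphic monad}

\subsection{Distributions in the Hecke category}

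For $K\in\sH^c$, let $K|_G$ be the restriction of the analytic de Rham complex of $K$ to the topological space $G$ (see Section \ref{frobenius}). By Lemma \ref{de-rham}, its stalks are the $K_g$. For a closed subset $Z\subseteq G$, put
\[ \Gamma(Z,K)^\vee=\varinjlim_{Z'}\Hom_\Bbbk\big(\Gamma(Z',K|_G),\Bbbk\big), \]
where $Z'$ runs through the compact open subsets of $Z$. Let $\cA_Z\in\sH$ be the object representing this functor of $K$.

\begin{para}\label{algebras}
A map $K\to K_1*\dots*K_n$ is the same as a map $m^*K\to K_1\boxtimes\dots\boxtimes K_n$ on $\bbG^n$. It induces a map $m^{-1}(K|_G)\to K_1|_G\boxtimes\dots\boxtimes K_n|_G$. This makes $\Gamma(G,-)^\vee$ lax monoidal, so $\cA_G$ is an algebra by Day convolution \cite[2.2.6, 4.8.1]{Lu}. In the same way $\cA_B\to\cA_G$ is a map of algebras, and $\cA_Z$ is an $\cA_B$-bimodule if $Z=BZB$. The unit is evaluation at $1$. Units are unique when they exist \cite[5.4.3]{Lu}, so in comparing these structures we need only consider $n\ge1$.
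\end{para}

Since $D(G)$ is dual to $C^{\rm an}(G)$, it is a right module over the ring $\mathbf D$ of algebraic differential operators on $\bbG_E$. Convolution of distributions makes it an algebra in $\sD(\bbG)$. Its modules in the category of complexes of $\frg$-modules are the complexes of $D(G)$-modules. The subalgebra $D(\frg,B)=D(B)\otimes_{U(\frb)}U(\frg)$ is the direct image of $D(B)$ under $\bbB\subseteq\bbG$.

\begin{proposition}\label{distributions}
For $\Bbbk=E$, there are compatible isomorphisms of algebras $e*D(G)*e\cong\cA_G$ and $e*D(\frg,B)*e\cong\cA_B$.
\end{proposition}

\begin{proof}
Represent $K\in\sH^c$ by a bounded complex of finitely generated projective right $\mathbf D$-modules. Then $K\otimes_{\mathbf D}C^{\rm an}(G_0)$ is a complex of spaces of compact type. It computes $\Gamma(G_0,K|_G)$, and its continuous dual is $\Hom_{\mathbf D}(K,D(G_0))$.

Its cohomology has countable dimension, because for $K=j_!\one_U$ it is $C_c^\infty(G_0\cap U(F))$ by Lemma \ref{de-rham}. Apply the open mapping theorem for LB-spaces to the map onto the cycles from the sum of the previous term and a complement of the boundaries. It shows that the differentials are strict and that the cohomology has the finest locally convex topology. So the continuous dual computes the full dual of the cohomology. Summing over the cosets of $G_0$ gives $\Hom(K,D(G))=\Gamma(G,K)^\vee$.

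Likewise $D(\frg,B)$ pairs with germs of functions along $B$, which gives a map $\Hom(K,D(\frg,B))\to\Gamma(B,K)^\vee$. For $K=j_!\one_U$ with $U\neq\bbG$, both sides vanish. For $K=\one$, the map is the identification of the $\frb$-homology of $D(B)$ with $D^\infty(B)$ in degree zero \cite[Proposition 3.1]{ST}.

The pairing of $\Hom_{\mathbf D}(K,D(G^n))$ with $K\otimes_{\mathbf D}C^{\rm an}(G^n)$ is defined for all complexes of projective modules on $\bbG^n$. It commutes with $\boxtimes$ and with direct image under the multiplication maps at the level of complexes, because convolution is the transpose of $m^*$. Hence our isomorphisms are lax monoidal. We conclude by (H1).
\end{proof}

\subsection{Logarithms}

\begin{para}\label{logs}
A \emph{logarithm} is a locally analytic homomorphism $\log:T\to\frt_\Bbbk$ whose derivative is the identity. Logarithms form a torsor under $\Hom(\Lambda,\frt_\Bbbk)$ \cite[Section 2]{AS}. Any branch of the logarithm on $F^\times$ gives a $W$-equivariant one.

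The restriction of $K\in\sH^c$ to $\bbB$ is a complex of unipotent connections pulled back from $\bbT$. Such a connection is given by a nilpotent $\frt$-module, and the functions $t\mapsto\exp(-\log t)z$ trivialize its sheaf of horizontal sections on $T$. In this way logarithms correspond bijectively to the natural trivializations which respect tensor products and the group law. Each logarithm therefore gives an isomorphism of algebras
\begin{equation}\label{trivialization}
\cA_B\cong e\otimes D^\infty(B).
\end{equation}
No higher coherence is involved, since both sides are sums of copies of $e$.

We let $B$ act on a $\Bbbk[\Lambda]$-module $V$ through $\Lambda$, twisted by $\delta_B^{-1/2}$. For $K\in\sH$, define
\[ I^{\rm aut}(K,V)=\cA_G*_{\cA_B}(K\otimes V)\in\Mod_{\cA_G}(\sH). \]
For $M\in\cO_\lambda$, regarded as an object of $\sH^c$ by (H2), the $\cA_B$-module $M\otimes V$ is the $D(\frg,B)$-module $\mathrm{Lift}(M)\otimes\pi_V'$. It does not depend on the logarithm. Indeed, a change of logarithm acts through the nilpotent part of the action of $\frt$ on $M$, which is zero.
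\end{para}

\begin{proposition}\label{aut-geometric}
Suppose that $\log$ is $W$-equivariant. For $K\in\sH^c$, the complex $\Hom(I^{\rm aut}(K,V),I^{\rm aut}(e,V'))$ has a natural finite filtration with graded pieces
\[ K_{\dot w}^\vee\otimes\Hom_{\Bbbk[\Lambda]}(V,w_*V'),\qquad w\in W. \]
\end{proposition}

\begin{proof}
By adjunction, the complex is
\[ \Hom_{D^\infty(B)}\big(V,\Gamma(G,K)^\vee\otimes_{D^\infty(B)}V'\big). \]
Filter $\cA_G$ by the $\cA_Z$, where $Z$ is a closed union of Bruhat cells and one cell is added at each step. The piece indexed by $w$ depends only on the restriction of $K$ to $\bbB\dot w\bbB$. This restriction lies in the bounded derived category of unipotent connections.

Suppose first that it is a single connection and that $V'$ is a single module. The isomorphism \eqref{trivialization} makes the local system $K|_{B\dot wB}$ equivariant for $B\times B$. The stabilizer of $\dot w$ acts on the stalk through the exponential of $\pm(\log t-w\log(w^{-1}t))$, which is zero. So the local system is equivariantly constant.

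We have $G=G_0B$, and $V'$ is projective over $D^\infty(B_0)$. Hence the corresponding piece of $\Gamma(G,K)^\vee\otimes_{D^\infty(B)}V'$ is $K_{\dot w}^\vee\otimes S_w^*$, placed in degree zero. Here $S_w$ is the Bruhat subquotient of the smooth induction $\ind_B^G\pi_{V'}$, and $S_w^*$ is its full dual.

The kernel $B^0$ of $B\to\Lambda$ is an increasing union of compact open subgroups. So $\Bbbk[\Lambda]$ is the colimit of the projective $D^\infty(B)$-modules cut out by their idempotents, and
\[ \Hom_{D^\infty(B)}(\Bbbk[\Lambda],S_w^*)=\big((S_w)_{B^0}\big)^*, \]
again in degree zero. By the classical geometric lemma \cite[Section 6]{Ca}, this is $w_*V'$ in our normalization. The functors just identified are exact in the connection and in $V'$, so the identification extends uniquely to complexes. Now apply $\Hom_{\Bbbk[\Lambda]}(V,-)$.
\end{proof}

\begin{proposition}\label{comparison}
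Form $I^{\rm aut}$ over $\C$, using any logarithm. There is an exact functor $\sP_\lambda\to\sC_{I^{\rm aut}}$ which sends $\vF^G_B(M,\pi_V)$ to $I^{\rm aut}(M,V)$ for $M\in\cO_\lambda$, and which is fully faithful after applying $\otimes_E\C$ to $\Hom$ complexes.
\end{proposition}

\begin{proof}
We first check that the tensor product defining $\vF^G_B(M,\pi_V)$ has no higher Tor groups. It may be computed over $D(\frg,B_0)$. A character of $B_0$ is a summand of a twist of $D^\infty(B_0)$, which has a finite free Chevalley--Eilenberg resolution over $D(B_0)$ \cite[Proposition 3.1]{ST}. So Verma modules have resolutions by finitely generated projective $D(\frg,B_0)$-modules. By d\'evissage, so do all $M\in\cO_\lambda$. The claim follows because $D(G_0)\otimes_{D(\frg,B_0)}-$ preserves short exact sequences of finitely presented modules \cite[last corollary of Part II]{AS}.

By (H2), $\sP_\lambda$ is therefore the thick subcategory of $\Mod_{D(G)}(\sD(\bbG)*e)$ generated by the objects $D(G)*_{D(\frg,B)}N$ with $N=M\otimes V\in\sH$. For two such modules, (H1) and Proposition \ref{distributions} give
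\[ \Hom_{D(\frg,B)}\big(N,D(G)*_{D(\frg,B)}N'\big)=\Hom_{\cA_B}(N,\cA_G*_{\cA_B}N'). \]
Hence $e*-$ embeds $\sP_\lambda$ in $\Mod_{\cA_G}(\sH)$ over $E$.

Now extend scalars, and induce along the natural map $\cA_{G,E}\otimes_E\C\to\cA_{G,\C}$. This carries $I^{\rm aut}$ over $E$ to $I^{\rm aut}$ over $\C$, if both are formed with one $W$-equivariant $E$-valued logarithm. We must compare the complexes $\Hom(I^{\rm aut}(K,V),I^{\rm aut}(K',V'))$. As $K'$ is dualizable, we may assume $K'=e$. By Proposition \ref{aut-geometric}, the comparison map is then an isomorphism on graded pieces. Finally, the generators $I^{\rm aut}(M,V)$ of $\sC_{I^{\rm aut}}$ are independent of the logarithm by \ref{logs}.
\end{proof}

\subsection{Frobenius equivariance}

\begin{proposition}\label{aut-bruhat}
Let $\Bbbk=\C$. For a suitable $a$ and a suitable logarithm, $I^{\rm aut}$ is $\Psi$-equivariant and $A_{I^{\rm aut}}$ is of Bruhat type. Moreover, $\epsilon A_{I^{\rm aut}}$ is the Hecke monad.
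\end{proposition}

\begin{proof}
Let $\Phi$ be the Frobenius of Proposition \ref{phi}. It preserves $\sH^c$. The description in \ref{algebras} of convolution, and of the algebras and bimodules $\cA_Z$, uses only smooth pullback, $\boxtimes$, and restriction to $F$-points. The functor $\Phi$ commutes coherently with all three. So $\Phi$ is a monoidal autoequivalence of $\sH$, and $\cA_B$, $\cA_G$ and the $\cA_Z$ are $\Phi$-equivariant together with these structures.

The stalk functor at $\dot w$ is $\Phi$-invariant. This gives an isomorphism $\Phi J_w\cong J_w$, which is the identity on $\epsilon J_w=\Hom(\one,J_w)=\one_{\dot w}^\vee$. The ring $\hat R=\End(e)$ is the endomorphism ring of the fibre functor at $1$ on unipotent connections on $\bbT$. As $\Phi$ respects tensor products, it preserves the primitive elements $\frt_\C=H^1_{\rm dR}(\bbT)^\vee$. It acts on them by a scalar $a$ with $|a|\neq1$. Lemma \ref{recognition} now gives $\Phi\cong\Psi$.

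The two equivariant structures on $J_w$ agree on $\epsilon J_w$, so they differ by an element of $1+\fm\hat R$. Every such element has the form $\Psi(u)/u$. Hence the two structures are isomorphic.

By the description in \ref{logs}, $\Phi$ acts on the torsor of logarithms by an affine map with linear part $a^{\pm1}$. So it has a unique fixed point. The fixed logarithm is $W$-equivariant, because $\Phi$ commutes with the automorphisms of $\bbT$. For this logarithm, the isomorphism \eqref{trivialization}, the functor $I^{\rm aut}$, and every step in the proof of Proposition \ref{aut-geometric} are $\Phi$-equivariant. By \eqref{monad-formula} and (H3), $A_{I^{\rm aut}}$ is of Bruhat type.

Finally, $\epsilon\cA_G=D^\infty(G)$, so $I^{\rm aut}(\one,V)=\one\otimes(D^\infty(G)\otimes_{D^\infty(B)}V)$. Thus the left side of \eqref{kleisli} is the space of $G$-maps $\ind_B^G\pi_{V'}\to\ind_B^G\pi_V$. Taking Iwahori invariants is fully faithful on these representations, and the dual of the invariants of $\ind_B^G\pi_V$ is the $\mathsf H$-module induced from $V$ \cite{Bo,Ca}. This gives the last assertion.
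\end{proof}

\section{The spectral monad}

We use the notation of Section \ref{steinberg}. In particular, $\cO_\Delta$ and $\cO_s$ are kernels on $\St$, and $\omega_w$ are functors to complexes of $R$-modules.

\subsection{Bezrukavnikov's functor}

The following functor is the finite part of the equivalence in \cite{Be}. We construct it directly, since we need its grading and the formula \eqref{costandard}.

\begin{proposition}\label{bez}
There is a fully faithful monoidal functor $\Bez:\sK\to D^b\Coh(\St)$ with $\Bez(\sfB_s)=\cO_s$, under which gradings correspond to the scaling of $\hg$. It satisfies
\begin{equation}\label{costandard}
\Hom(K,J_w)=\omega_w(\Bez K)^\vee(\ell(w))[-\ell(w)],
\end{equation}
where $\vee$ denotes the $R$-linear dual.
\end{proposition}

\begin{proof}
Base change to the Kostant section $\htt/W\to\hg/\hG$ is a monoidal functor $\kappa$ from $\mathrm{QCoh}(\St)$ to $\mathrm{QCoh}(\htt\times_{\htt/W}\htt)$. It respects gradings and sends $\cO_s$ to $\sfB_s$.

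Let $K$ be a product of kernels $\cO_s$. By Lemmas \ref{window} and \ref{recursion}, $\omega_w(K)$ is a free module in degree zero, and the graded ranks of the $\omega_w(K)^\vee(\ell(w))$ obey the recursion of Lemma \ref{ranks}. By Lemma \ref{torus}, $\Hom(K,\cO_\Delta)=\omega_1(K)^\vee$. Hence $\kappa$ gives a map
\[ \Hom(K,\cO_\Delta)\to\Hom_\sK(\kappa K,R) \]
between free graded modules of the same graded rank. Over the regular semisimple locus, $\St$ is a disjoint union of copies of $\htt^{\rm rs}/\hT$, and $\kappa$ forgets the action of $\hT$. So the map is injective, and hence bijective.

The kernels $\cO_s$ are self-dual. It follows that $\kappa$ identifies the full subcategory on their products with the ordinary category of products of the $\sfB_s$. The inverse extends uniquely to the required functor on $\sK$. Iterating Lemma \ref{recursion} gives $\omega_1(K*J_w^{-1})=\omega_w(K)(-\ell(w))[\ell(w)]$, which is \eqref{costandard}.
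\end{proof}

\begin{lemma}\label{trivial-rep}
The complex $\Bez(\one)$ is a shift of the line bundle $\mathcal L=\cO(-\rho,-\rho)$ on the zero section $(\Fl\times\Fl)/\hG\subseteq\St$.
\end{lemma}

\begin{proof}
We have $\one*\sfB_s=0=\sfB_s*\one$. Let $\mathcal G$ be the direct image of $\Bez(\one)$ under the affine map to $(\Fl\times\Fl)/\hG$. Then $\mathcal G$ has zero direct image along each of the $\mathbb P^1$-fibrations attached to the simple roots, in either factor. So $\mathcal G(\rho,\rho)$ is fixed by pushing forward and pulling back along each of them. Along a reduced word for the longest element $w_0$, these functors compose to $\cO\otimes R\Gamma(\Fl,-)$. Hence $\mathcal G=\cO(-\rho,-\rho)\otimes Q$ for a complex $Q$ of representations of $\hG$.

The ring $\cO(\hg)$ acts on $H^j(Q)$. Looking at fibres, we see that a linear form which vanishes on some Borel subalgebra acts by zero. The remaining, central, linear forms act nilpotently. So $H^j(Q)$ is finite dimensional. The map $\iota_{w_0}$ is an open immersion, and $\cO(-\rho,-\rho)$ has weight zero there. By Lemma \ref{window}, the only weight of $H^j(Q)$ is zero. Thus every cohomology sheaf of $\Bez(\one)$ is an iterated extension of copies of $\mathcal L$.

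Map the top cohomology sheaf onto $\mathcal L$, and map $\mathcal L$ into the bottom one. This gives a nonzero element of $\Ext^{\le0}(\one,\one)=\C$. It must be an isomorphism, which proves the lemma.
\end{proof}

\subsection{The Eisenstein functor}

Put $I^{\rm spec}(K,V)=\Eis(\Bez K,V)$. This is $\sK$-linear for the action of $\sK$ on $D^b\Coh(X)$ by the kernels $\Bez(K)\otimes\cO(\rho,-\rho)$. Rescaling $N$ makes it $\Psi$-equivariant.

\begin{proposition}\label{spec-bruhat}
The algebra $A_{I^{\rm spec}}$ is of Bruhat type, and $\epsilon A_{I^{\rm spec}}$ is the Hecke monad.
\end{proposition}

\begin{proof}
We omit $\Bez$ from the notation. Let $d=\dim\Fl$. Let $\mathcal Z=Y_{\hB}\times_{Y_{\hG}}Y_{\hB}$, with its projections $\mu_1,\mu_2$ and its map $\nu$ to $\St$. The map $Y_{\hB}\to Y_{\hG}$ is a regular embedding with normal bundle $(\hg/\hb)^{\oplus2}$, followed by a bundle with fibre $\Fl$. Its dualizing complex is therefore $\det(\hg/\hb)[-d]$, in internal degree $-d$. The object $I^{\rm spec}(R,V')$ is the direct image of $V'$ under $Y_{\hB}\to X$. By base change and duality, the right side of \eqref{monad-formula} is
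\begin{equation}\label{on-Z}
\Hom_{\mathcal Z}\big(\nu^*K,\ \mu_1^*V^\vee\otimes\mu_2^*V'\otimes\cO(-\rho,\rho)\otimes\mu_1^*\det(\hg/\hb)[-d]\big).
\end{equation}
Here $V^\vee$ is the dual perfect complex on $\hT$.

Filter this by local cohomology along the strata of $\hB\backslash\hG/\hB$. Fix $w$, and put
\[ H=\hB\cap w\hB w^{-1},\qquad \frv=\hg/(\hb+w\hb),\qquad c=\dim\frv=d-\ell(w). \]
The local cohomology of the structure sheaf along the stratum $\mathrm{pt}/H$ has an exhaustive filtration with pieces $\operatorname{Sym}^n\frv\otimes\det\frv[-c]$. The fibre of $\mathcal Z$ over this stratum is a derived intersection, with smooth truncation $Y_H$ and excess bundle $\frv^{\oplus2}$. Its structure sheaf is filtered by the $\bigwedge^j(\frv^{\oplus2})^*[j]$. Moreover, $\Hom(\nu^*K,-)$ commutes with filtered colimits of uniformly bounded below complexes.

Thus the piece of \eqref{on-Z} indexed by $w$ is filtered by the complexes
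\[ \Hom_{Y_H}(\nu^*K,V^\vee\otimes w_*V'\otimes Q_{n,j}), \]
where
\[ Q_{n,j}=\cO(-\rho,\rho)\otimes\det(\hg/\hb)\otimes\det\frv\otimes\operatorname{Sym}^n\frv\otimes{\textstyle\bigwedge^j}(\frv^{\oplus2})^*[j-c-d]. \]
The first three factors have weights $\rho-w\rho$, $-2\rho$ and $-\rho-w\rho$. Their sum is the weight of $\det(\frv^{\oplus2})$. All weights of $\frv$ are negative roots. So the weights of $Q_{n,j}$ lie in $-Q^+\setminus\{0\}$, except when $(n,j)=(0,2c)$. In that case $Q_{n,j}$ is the trivial line, in cohomological degree $\ell(w)$ and internal degree $c-d=-\ell(w)$.

By Lemma \ref{torus}, only this last term contributes, and it can be computed on $Y_{\hT}$. There $\nu$ is multiplication by $1-q\neq0$ on $\htt$. So the piece indexed by $w$ is
\[ \omega_w(K)^\vee(\ell(w))[-\ell(w)]\otimes\Hom(V,w_*V'). \]
By \eqref{costandard}, this is $\Hom(K,J_w)\otimes\Hom(V,w_*V')$. All the maps used are natural and compatible with scaling. This proves the first assertion.

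For the second, let $\mathrm{Loc}_H\subseteq Y_H$ be the derived zero locus of $\nu$. Let $\mathcal S$ be the direct image of the structure sheaf under $\mathrm{Loc}_{\hB}\to\mathrm{Loc}_{\hG}$. By \cite[Theorem 1.9]{BCHN}, $\End(\mathcal S)=\mathsf H$ in degree zero, and the action of $\cO(\hT)$ on $\mathcal S$ is through the Bernstein subalgebra. So the objects $\mathcal S_V=\mathcal S\otimes_{\C[\Lambda]}V$ satisfy
\[ \Hom(\mathcal S_V,\mathcal S_{V'})=\Hom_{\C[\Lambda]}(V,\mathsf H\otimes_{\C[\Lambda]}V'), \]
compatibly with composition.

Let $i:X_0\to X$ be the derived zero locus of $\nu$, viewed as a section of the bundle $\hb$. It is a bundle $r:X_0\to\mathrm{Loc}_{\hG}$ with fibre $\Fl$. By Lemma \ref{trivial-rep} and base change, $I^{\rm spec}(\one,V)$ is a fixed shift of $i_*(r^*\mathcal S_V\otimes\cO(-2\rho))$. The Koszul filtration of $i^*i_*$ filters $\Hom(I^{\rm spec}(\one,V),I^{\rm spec}(\one,V'))$ by the complexes
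\[ \Hom\big(\mathcal S_V,\mathcal S_{V'}\otimes R\Gamma(\Fl,{\textstyle\bigwedge^j}\hb)\big)[-j]. \]
The bundle $\hb$ is an extension of a trivial bundle by $\Omega^1_\Fl$, so $\hG$ acts trivially on the cohomology groups which appear. The terms with $j>0$ therefore lie in positive degrees. By \eqref{kleisli}, $\epsilon A_{I^{\rm spec}}$ is the Hecke monad.
\end{proof}

\section{The embedding}

\begin{theorem}\label{main}
There is an exact functor $\mathfrak A:\sP_\lambda\to D^b\Coh(X)$ which sends $\vF^G_B(M,\pi_V)$ to $\Eis(\Bez M,V)$ for $M\in\cO_\lambda$, and which is fully faithful after applying $\otimes_E\C$ to $\Hom$ complexes.
\end{theorem}

\begin{proof}
By Propositions \ref{aut-bruhat} and \ref{spec-bruhat} and Theorem \ref{rigidity}, we have $A_{I^{\rm aut}}\cong A_{I^{\rm spec}}$. Taking compact objects in \ref{monads} gives an equivalence $\sC_{I^{\rm aut}}\cong\sC_{I^{\rm spec}}$ which matches the two functors on $\sH^c\times\sT^c$. Compose it with the functor of Proposition \ref{comparison}.
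\end{proof}

\begin{proposition}\label{contains}
Let $P\supseteq B$ be a parabolic subgroup and $M\in\cO^{\mathfrak p,\infty}_\lambda$. Let $\pi$ be a smooth representation of finite length of the Levi quotient, all of whose constituents have Iwahori-fixed vectors. Then $\vF^G_P(M,\pi)\in\sP_\lambda$.
\end{proposition}

\begin{proof}
By the main theorem of \cite{AS}, $\vF^G_P$ is exact in both arguments, and $\vF^G_P(M,\ind_B^P\pi_V)=\vF^G_B(M,\pi_V)$. The latter lies in $\sP_\lambda$ by induction on the length of $M$. Each $\pi$ as in the statement embeds in the induction of its Jacquet module. So it has a right resolution by representations $\ind_B^P\pi_V$.

The Iwahori--Hecke algebra of the Levi quotient is finite over its centre and has finite global dimension. Hence the category of such $\pi$ has finite homological dimension. In its bounded derived category, $\pi$ is then a direct summand of a sufficiently long naive truncation of the resolution. Now apply $\vF^G_P(M,-)$.
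\end{proof}

\begin{example}
The three constituents of Breuil's representation $\Sigma(k,\mathscr L)$ \cite{Br} are of the form in Proposition \ref{contains}. So are the constituents of Schraen's representation $\Sigma(\lambda,\mathscr L,\mathscr L')$ \cite{Sc}, and those of the locally analytic generalized Steinberg representations of $\mathrm{GL}_n(F)$ \cite{OS}. Their duals therefore lie in a principal block. All Ext groups between them, with their Yoneda products, are computed on $X$.
\end{example}

\begin{corollary}\label{consequences}
The idempotent completion of $\sP_\lambda\otimes_E\C$ depends only on $q$ and the root datum of $\bbG$. The ring $\cO(\hG\times\hg)^{\hG}$ acts on its identity functor. The subring $\cO(\hG)^{\hG}=\C[\Lambda]^W$ acts on $\vF^G_B(M,\pi_V)$, for $M\in\cO_\lambda$, through its action on $V$.
\end{corollary}

\begin{proof}
The completion is the thick subcategory of $D^b\Coh(X)$ generated by the $I^{\rm spec}(K,V)$, where $K\in\sH^c$ and $V$ is supported on $\hT(\overline{\mathbb Q}_p)$. Functions on $X$ act on it, and the last assertion is the projection formula.
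\end{proof}

By contrast, the centre of the category of all solid locally $\Qp$-analytic representations is just the centre of the distribution algebra \cite{LSW}.

\part*{Part II}

\section{Frobenius on algebraic $D$-modules}\label{frobenius}

Let $Y$ be a smooth $F$-variety. Let $|Y|$ be the Berkovich space of $Y_\Bbbk$, and let $\Omega_Y$ be its analytic de Rham complex, a sheaf of commutative dg algebras. For a complex $K$ of left $D$-modules, $\DR K=\Omega_Y\otimes K$ is an $\Omega_Y$-module. There are natural maps
\begin{equation}\label{dr-maps}
f^*\DR K\to\DR f^*K,\qquad \DR K\boxtimes\DR L\to\DR(K\boxtimes L).
\end{equation}
For smooth $f$ they are defined, and associative, at the level of complexes. For holonomic $K$, the first map exists for every $f$.

By the Poincar\'e lemma, the restriction of $\Omega_Y$ to $Y(F)\subseteq|Y|$ is quasi-isomorphic to the constant sheaf $\Bbbk$. We write $K|_{Y(F)}$ for the restriction of $\DR K$. Let $\sD^0(Y)$ be the stable subcategory generated by the $j_!\one_U$, where $U\subseteq Y$ is open and defined over $F$. These categories are preserved by $f^*$ and $\boxtimes$.

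\begin{lemma}\label{de-rham}
We have $\DR(j_!\one_U)=j_!\Omega_U$. On $\sD^0$, the functor $\DR$ is fully faithful and the maps \eqref{dr-maps} are isomorphisms.
\end{lemma}

\begin{proof}
By GAGA, $\DR$ commutes with proper direct images of coherent $D$-modules. For the first claim, resolution of singularities and topological proper base change reduce us to the case where $Z=Y\setminus U$ is a divisor with simple normal crossings. Then $\DR(j_!\one_U)$ is quasi-isomorphic to $\Omega_Y(\log Z)(-Z)$.

Consider its stalk at a point of a component $x=0$ of $Z$. The Lie derivative along $x\partial_x$ is homotopic to zero. It multiplies the coefficient of $x^n$ by $n$, and only $n\geq1$ occurs. Since $|1/n|$ grows at most polynomially, it is bijective on germs. So the stalk vanishes.

This proves the first claim, and the claim about \eqref{dr-maps} follows by checking on generators. Full faithfulness now says that
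\[ R\Gamma_{\rm dR}(U,L)\to R\Gamma(|U|,\DR L) \]
is an isomorphism for $L\in\sD^0(Y)$. By resolution again, $L$ is built from objects $f_*\one_{Y'}$ with $Y'$ smooth and $f$ proper. For these, the statement is Kiehl's theorem that the algebraic and analytic de Rham cohomology of the smooth variety $f^{-1}(U)$ agree \cite{Ki}.
\end{proof}

\begin{para}\label{hk}
We use Hyodo--Kato theory in the following form \cite[Theorem 1.7]{BGV}. There is a symmetric monoidal realization $R\Gamma_{\rm HK}$ of rigid analytic motives over $\C$ in the derived $\infty$-category of $(\varphi,N)$-modules over $\breve{\mathbb Q}_p$. In the case of good reduction it is rigid cohomology. Its extension of scalars to $\C$ is equivalent, as a monoidal realization, to overconvergent de Rham cohomology.

Diagonal maps make the motives of spaces into coalgebras. So for quasi-compact smooth dagger spaces $S$ over $\C$, we get a functorial equivalence of $E_\infty$-algebras
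\[ R\Gamma_{\rm HK}(S)\otimes_{\breve{\mathbb Q}_p}\C\cong R\Gamma_{\rm dR}(S), \]
and $\varphi$ is a functorial semilinear automorphism of the algebra $R\Gamma_{\rm HK}(S)$.
\end{para}

\begin{proposition}\label{phi}
Let $\Bbbk=\C$. The categories $\sD^0(Y)$ carry $\C$-linear autoequivalences $\Phi$ with the following properties.
\begin{enumerate}[(i)]
\item They fix the objects $j_!\one_U$. They commute with pullbacks and with tensor products of connections.
\item They commute coherently with smooth pullbacks, with $\boxtimes$, and with $K\mapsto K|_{Y(F)}$, where $\Phi$ acts trivially on sheaves on $Y(F)$.
\item There is $c\in\C^\times$ with $|c|\ne1$ such that $\Phi=c$ on $H^1_{\rm dR}(\bbT)$ for every split torus $\bbT$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $q=p^f$. Choose a continuous automorphism $\tau$ of $\C$ over $F$ which induces the $f$-th power of Frobenius on $\breve{\mathbb Q}_p$. The space $|Y|$ has no boundary. So the derived sections of $\Omega_Y$ over an open set are the limit of the $R\Gamma_{\rm dR}(S)$, where $S$ runs over the compact strictly analytic domains in that set with their dagger structures. By \ref{hk}, $\varphi^f\otimes\tau$ is thus a $\tau$-semilinear automorphism of the sheaf of $E_\infty$-algebras $\Omega_Y$, functorial in $Y$.

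Since $Y$ is defined over $F$, $\tau$ also acts semilinearly on the ringed space $(|Y|,\Omega_Y)$ by transport of structure. Compose the first action with the inverse of the second. We obtain a $\C$-linear automorphism of the functor $Y\mapsto(|Y|,\Omega_Y)$. It acts on the categories of $\Omega_Y$-modules, coherently with all pullbacks and tensor products, and it fixes each $j_!\Omega_U$.

This automorphism fixes $Y(F)$ pointwise. It acts trivially on the restriction of $\Omega_Y$ to $Y(F)$, because that restriction is the initial sheaf of $\C$-algebras. Lemma \ref{de-rham} transports the action to $\sD^0(Y)$, and this proves (i) and (ii).

For (iii), pullback along characters reduces us to $\mathbb G_m$. Its $H^1_{\rm dR}$ is that of the dagger unit circle, on which $\varphi$ has slope one.
\end{proof}

\section{Weights on the Steinberg stack}\label{steinberg}

We view $\St$ as $\{(x,y)\in\hb\times\Fl:x\in\hb_y\}/\hB$. Let $\cO_\Delta$ be the unit for convolution. For a simple reflection $s$, let $f_s:\hb/\hB\to\hat{\mathfrak p}_s/\hat P_s$ be the natural map, and let $\cO_s$ be the kernel of $f_s^*f_{s*}$. The fibre of $f_s$ over $x$ is the derived zero locus of the vector field $x$ on $\hat P_s/\hB=\mathbb P^1$. So $f_s$ has trivial dualizing complex, and $\cO_s$ is self-dual.

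Call a complex on $\St$ \emph{finite} if it lies in the thick subcategory generated by the convolution products of the $\cO_s$, including $\cO_\Delta$. For $w\in W$, let $\iota_w:\htt/\hT\to\St$ be the map $x\mapsto(x,w\hB)$. Put
\[ \omega_w(K)=(\iota_w^*K)^{\hT}, \]
a complex of modules over $R=\cO(\htt)$. The \emph{weights of $K$ at $w$} are the $\hT$-weights of its derived fibre at $(0,w\hB)$. Let $Q^+$ be the convex cone spanned by the roots of $\hb$. Internal degrees refer to the scaling of $\hg$, with linear forms in degree one.

\begin{lemma}\label{line}
Let $\hT$ act on $\mathbb P^1$ so that the coordinate $z$ has weight $\beta\ne0$. Let $\cF$ be a bounded above equivariant complex with coherent cohomology.
\begin{enumerate}[(i)]
\item The weights of $R\Gamma(\cF)$ and of $R\Gamma(\cF\otimes\Omega^1)$ lie in the convex hull of the weights of the derived fibres $\cF_0$ and $\cF_\infty$.
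\item Suppose that, among the weights in $\mathbb Z\beta$, only non-negative multiples of $\beta$ occur in $\cF_0$ and only $0$ occurs in $\cF_\infty$. Then $R\Gamma(\cF(-[0]))^{\hT}=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complex $\cF$ is a sum of shifts of line bundles and of cyclic torsion sheaves at the fixed points. For each of these, (i) is clear from the monomial bases. In (ii), we may discard the summands whose weights are not in $\mathbb Z\beta$. The others are the sheaves $\cO(-n[0])$ and $z^n\cO_0/z^m\cO_0$ with $0\le n<m$. After twisting by $\cO(-[0])$, their cohomology is spanned by positive powers of $z$.
\end{proof}

\begin{lemma}\label{window}
The weights at $w$ of a finite complex lie in $Q^+\cap wQ^+$. Moreover, $\omega_1(\cO_\Delta)=R$, and $\omega_w(\cO_\Delta)=0$ for $w\ne1$.
\end{lemma}

\begin{proof}
Near $y=\hB$, both the coordinates on $\Fl$ and the equations of $\St$ in $\hb\times\Fl$ have the positive roots as their weights. The Tate resolution of $\cO_\Delta$ is generated by variables with these weights. So the weights of $\cO_\Delta$ at $1$ lie in $Q^+$, and the weight $0$ occurs once, in degree zero. Its fibres at the other $w$ vanish. The second assertion follows by the graded Nakayama lemma.

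Let $\ell\subseteq\Fl$ be the line $w\hat P_s/\hB$. By base change, the fibre of $K*\cO_s$ at $(0,w\hB)$ is filtered by $R\Gamma(\ell,K|_\ell)$ and $R\Gamma(\ell,K|_\ell\otimes\Omega^1)[1]$. By Lemma \ref{line}(i) and induction, the weights of a finite complex at every $w$ lie in $Q^+$.

Exchanging the two factors of $\St$ preserves finite complexes. It carries the point indexed by $w$ to the point indexed by $w^{-1}$, and it twists the weights by $w^{-1}$. So the weights at $w$ also lie in $wQ^+$.
\end{proof}

\begin{lemma}\label{recursion}
Let $K$ be finite and $ws>w$. Then $\omega_{ws}(K*\cO_s)=\omega_w(K*\cO_s)$, and there is a natural triangle
\[ \omega_{ws}(K)(-1)\to\omega_w(K*\cO_s)\to\omega_w(K), \]
whose second map is induced by $\cO_s\to\cO_\Delta$.
\end{lemma}

\begin{proof}
The first claim holds because $\iota_w$ and $\iota_{ws}$ have the same composite with $f_s$. Let $\ell$ be as above, with $0=w\hB$ and $\infty=ws\hB$. Its coordinate has weight $\beta=w\alpha_s>0$. We have $\iota_w^*(K*\cO_s)=R\Gamma(Z,K|_Z)$, where $Z\subseteq\htt\times\ell$ is the divisor
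\[ Z=Z_\beta+Z_0+Z_\infty,\qquad Z_\beta=\ker\beta\times\ell,\quad Z_0=\htt\times\{0\},\quad Z_\infty=\htt\times\{\infty\}. \]
The second map of the triangle is restriction to $Z_0$. The ideal $\mathcal I$ of $Z_0$ in $Z$ lies in an exact sequence
\[ 0\to\beta\cdot\cO_{Z_\infty}\to\mathcal I\to\cO_{Z_\beta}(-Z_0)\to0. \]
The first term contributes $\omega_{ws}(K)(-1)$.

We claim that the last term contributes nothing. We may assume that $K$ is a product of kernels $\cO_t$, and hence graded. By Nakayama's lemma, it is enough to show that $R\Gamma(\ell,K|_\ell(-[0]))^{\hT}=0$. We have $Q^+\cap\mathbb Z\beta=\mathbb Z_{\ge0}\beta$ and $wsQ^+\cap\mathbb Z\beta=\mathbb Z_{\le0}\beta$. So this follows from Lemma \ref{window} and Lemma \ref{line}(ii).
\end{proof}

\begin{lemma}\label{torus}
Let $H=\hB\cap w\hB w^{-1}$, and let $S$ be $\frh$ or $H\times\frh$. Let $\cF$ be the pullback of a finite complex to $S/H$ along $\frh/H\to\St$, preceded by $\nu$ in the second case. Let $\mathcal G$ be the pullback of a perfect complex along the projection $S\to S^{\hT}$. Then
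\[ \Hom_{S/H}(\cF,\mathcal G)=\Hom_{S^{\hT}/\hT}(\cF|_{S^{\hT}},\mathcal G|_{S^{\hT}}), \]
and $\Hom_{S/H}(\cF,\mathcal G\otimes Q)=0$ for every representation $Q$ with weights in $-Q^+\setminus\{0\}$.
\end{lemma}

\begin{proof}
We may assume that the finite complex is graded. Take its minimal free resolution on $\frh$. By Lemma \ref{window}, $\cF$ is then $\hT$-equivariantly a complex of free modules generated in weights in $Q^+$. The weights of $\cO(S)$ lie in $-Q^+$, and its weight zero part is $\cO(S^{\hT})$. The cohomology of $H$ is computed by $(\bigwedge^\bullet\mathfrak u^*\otimes-)^{\hT}$, where $\mathfrak u$ is the Lie algebra of the unipotent radical. The weights of $\mathfrak u^*$ are negative roots. Since $Q^+$ contains no line, an invariant has weight zero in every one of these factors. Both claims follow.
\end{proof}

\section{The stack $X$ and $(\varphi,\Gamma)$-modules}

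\begin{para}
The stack $X$ is defined over $\mathbb Q$, and it is a classical local complete intersection. Indeed, it is cut out of $\hG\times\hg\times\Fl$ by $\dim\Fl$ equations which are linear in $N$. At $(\varphi,y)$, the relations among them are the $\xi$ in the nilradical of $\hb_y$ with $\Ad(\varphi)\xi=q\xi$. As there are finitely many nilpotent orbits, the triples $(\varphi,\xi,y)$ form a variety of dimension at most $\dim\hG+\dim\Fl$. So $X$ has the expected dimension.
\end{para}

Now let $F=\Qp$. Let $\mathscr U$ be the category of $(\varphi,\Gamma)$-modules over the Robba ring $\mathcal R_E$ which are successive extensions of modules $\mathcal R_E(\chi)$ with $\chi$ unramified. It is Tannakian. Fontaine's functor $D_{\rm pdR}$ is a fibre functor on it. This functor carries a nilpotent operator $\nu$, which vanishes exactly on the de Rham objects \cite[Section 3]{BHS}.

\begin{proposition}\label{tannakian}
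The category $\mathscr U$ is tensor equivalent to the category of triples $(V,\varphi,N)$, where $V$ is a finite dimensional $E$-vector space and, in some basis, $\varphi\in\mathrm{GL}(V)$ is upper triangular and $N\in\End(V)$ is strictly upper triangular. Under this equivalence, $(D_{\rm pdR},\nu)$ becomes $(V,N-p\varphi N\varphi^{-1})$.
\end{proposition}

\begin{proof}
Index the simple objects by their crystalline Frobenius eigenvalues $b\in E^\times$. The Tannaka group is the semidirect product of the diagonalizable group with character group $E^\times$ and a pro-unipotent group. Let $\mathfrak l$ be the Lie algebra of the latter, with lower central series $\mathfrak l^m$. A splitting decomposes $\mathfrak l$ as a product of weight spaces. We write $\nu=\sum_b\nu_b\in\mathfrak l$.

For $\chi$ unramified, $H^2(\mathcal R_E(\chi))=0$. The space $H^1(\mathcal R_E(\chi))$ has dimension $2$ if $\chi=1$, and dimension $1$ otherwise \cite{Liu}. So $\mathfrak l$ is free pro-nilpotent, with two generators of weight $1$ and one of every other weight.

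By \cite{Ber}, the de Rham objects of $\mathscr U$ are the usual $(\varphi,N)$-modules with eigenvalues in $E$. Hence the quotient of $\mathfrak l$ by all the $\nu_b$ is abelian of dimension two, with weights $1$ and $1/p$. It follows that $\mathfrak l$ is freely generated by the $\nu_b$ with $b\ne1/p$, together with elements $u$ and $n$ of weights $1$ and $1/p$. It also follows that $\nu_{1/p}\in\mathfrak l^2$, and that $[u,n]$ occurs in it with a nonzero coefficient. Rescaling $n$, we make this coefficient $1$.

Suppose that $r=\nu_{1/p}-[u,n]$ lies in $\mathfrak l^m$, with $m\ge2$. Modulo $\mathfrak l^{m+1}$, write
\[ r=[x,n]+[u,y]+\sum_{b\neq1/p}[z_b,\nu_b]. \]
Here $x,y,z_b\in\mathfrak l^{m-1}$ have weights $1$, $1/p$ and $1/(pb)$, and we can take $x=y=0$ if $m=2$. Replace $u$ by $u+x$ and $n$ by $n+y$. Replace $\nu$ by $e^{-\ad z}\nu$, where $z=\sum z_b$; this amounts to changing the splitting. The new error $r$ lies in $\mathfrak l^{m+1}$. These corrections converge, so we may assume $\nu_{1/p}=[u,n]$.

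Now put
\[ N_b=(1-pb\,e^{\ad u})^{-1}\nu_b\quad(b\neq1/p),\qquad N_{1/p}=\frac{\ad u}{1-e^{\ad u}}\,n. \]
Together with $u$, these are again free generators. On a representation $V$, let $\varphi$ act on the weight space $V_b$ by $be^u$, and let $N=\sum N_b$. Then $N-p\varphi N\varphi^{-1}=\nu$. Conversely, the grading and $u$ are recovered from the Jordan decomposition of $\varphi$, and the $N_b$ are the weight components of $N$. The triangularity condition says precisely that $\mathfrak l$ acts nilpotently.
\end{proof}

\begin{corollary}\label{local-model}
Let $\bbG=\mathrm{GL}_n$, and fix integers $h_1<\dots<h_n$. For local Artinian $E$-algebras $A$ with residue field $E$, the following groupoids are equivalent, functorially in $A$.
\begin{enumerate}[(i)]
\item The $(\varphi,\Gamma)$-modules of rank $n$ over $\mathcal R_A$ whose reduction has Sen weights $h_i$ and becomes a successive extension of unramified characters after inverting $t$.
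\item The $A$-points of $X$ whose reduction $(\varphi,N)$ is triangular as in Proposition \ref{tannakian}.
\end{enumerate}
The semistable modules correspond to the locus $\nu=0$.
\end{corollary}

\begin{proof}
By \cite[Proposition 1.1]{Wu}, a module whose reduction has weights $h_i$ is the same as a module $D_0$ whose reduction has all weights zero, together with a $\nu$-stable complete flag in $D_{\rm pdR}(D_0)$. The two modules agree after inverting $t$. The condition in (i) then says that $D_0\in\mathscr U$. Apply Proposition \ref{tannakian} to objects with an action of $A$. Flatness over $A$ can be tested on the fibre functor, since that functor is exact and faithful.
\end{proof}

Finally, suppose that $K$ is supported over the nilpotent cone. Since $\nu=(1-q)N$ on $\htt$, the sheaf $\Eis(K,V)$ is supported on pairs $(\varphi,N)$ which are triangular in this sense. So, after enlarging $E$, the corollary applies at every $\overline{\mathbb Q}_p$-point of its support.

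\end{document}
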